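\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{a4wide}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Stability of Landau solutions of arbitrary size]{Asymptotic stability of Landau solutions of arbitrary size under symmetric $L^3$-perturbations, and the sharp range of $L^q$ decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Landau solution $v_c$, $|c|>1$, is asymptotically stable under small axisymmetric $L^3$-perturbations, with or without swirl. The same holds for perturbations with $N$-fold rotational symmetry if $(2N-1)(|c|-1)>8$, hence without any symmetry if $|c|>9$. We also find the exact range $3<q<q_*$ of finite exponents for which small perturbations decay in $L^q$. Without symmetry, $q_*=\frac{45}{7}c^2+O(1)$ as $|c|\to\infty$, and a generic perturbation is unbounded at the origin. This answers a question of Li, Zhang and Zhang in the negative. With any nontrivial rotational symmetry and $|c|$ large, the decay holds up to and including $q=\infty$.
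\end{abstract}

\maketitle

\section{Introduction}

We consider a viscous incompressible fluid in $\R^3$ driven by a point force:
\begin{equation}\label{NS}
\begin{cases}
u_t-\Delta u+(u\cdot\nabla)u+\nabla\varpi=b\,\delta_0e_1,\\
\nabla\cdot u=0,\\
u(x,0)=u_0(x).
\end{cases}
\end{equation}
Let $(r,\theta,\phi)$ be spherical coordinates about the $x_1$-axis, and let $\mu=\cos\theta$. Landau \cite{La} found the stationary solutions
\begin{equation}\label{vc}
v_c=\frac2r\Big(\frac{c^2-1}{(c-\mu)^2}-1\Big)e_r-\frac{2\sin\theta}{r(c-\mu)}\,e_\theta,\qquad |c|>1 .
\end{equation}
The corresponding force $b=b(c)$ tends to $0$ as $|c|\to\infty$. It is unbounded as $|c|\to1$, when $v_c$ becomes a thin and fast jet. By a theorem of \v Sver\'ak \cite{Sv}, up to rotations there are no other nonzero $(-1)$-homogeneous stationary flows that are smooth away from the origin.

The perturbation $w=u-v_c$ solves
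\begin{equation}\label{PNS}
w_t+\LL w+\PP\nabla\cdot(w\otimes w)=0,\qquad \nabla\cdot w=0,\qquad w(\cdot,0)=w_0,
\end{equation}
where $\PP$ is the Leray projector and
\[
\LL w=-\Delta w+\mathcal Bw,\qquad \mathcal Bw=\PP\nabla\cdot(v_c\otimes w+w\otimes v_c).
\]

For large $|c|$, asymptotic stability in $L^2$ is due to Karch and Pilarczyk \cite{KP}; see also \cite{KPS}. Li, Zhang and Zhang \cite[Theorem 1.1]{LZZ} proved, for $|c|$ larger than some constant $c_3$, that \eqref{PNS} is locally well posed in $L^3$ and that small solutions are global and tend to zero. For $3<q<\infty$ they obtained the decay rate $t^{\frac3{2q}-\frac12}$ in $L^q$ under a further condition $|c|>\tilde c_q$. In \cite[Remark 1.2]{LZZ} they suggested that this condition should be independent of $q$, and raised the problem of $L^\infty$ decay. Zhao and Zheng \cite{ZZ} treated other homogeneous solutions. Bradshaw and Wang \cite{BW} allowed any background flow that is small in $L^{3,\infty}$, as well as data in Lorentz spaces, and Bradshaw and Palmer \cite{BP} extended the $L^2$ theory to general domains. All these works assume that the background flow is small, so that $\mathcal B$ is dominated by the Laplacian. Since $\mathcal B$ has the same scaling as the Laplacian, this assumption cannot be removed by shortening the time interval.

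The homogeneous solutions $(r^zU,r^{z-1}P)$ of the linearized stationary system
\begin{equation}\label{LS}
-\Delta u+(v_c\cdot\nabla)u+(u\cdot\nabla)v_c+\nabla\varpi=0,\qquad\nabla\cdot u=0\qquad\text{in }\R^3\setminus\{0\}
\end{equation}
have been studied in connection with steady flows. Kwon and Tsai \cite{KT} considered axisymmetric solutions with $\re z=-1$, treating the swirl analytically and the remaining part numerically. Shi and Zhang \cite{SZ} classified the solutions with $z=-1$ for every $c$. Jia and \v Sver\'ak \cite{JS} expanded the exponents near $z=-2$ for large $|c|$. We will see that the evolution problem is governed by the exponents with $\re z\ge-\frac12$.

\subsection{$L^3$ mild solutions}
Let $N\in\{1,2,\dots\}\cup\{\infty\}$. A vector field is \emph{$N$-symmetric} if $w(Rx)=Rw(x)$ for the rotation $R$ by $2\pi/N$ about the $x_1$-axis, or for all rotations about this axis if $N=\infty$. The same term is used for scalars and tensors. Thus $N=1$ means no symmetry, and $N=\infty$ means axisymmetry with swirl allowed. Let $L^p_N$ be the space of divergence-free $N$-symmetric fields in $L^p(\R^3)$. We call $(c,N)$ \emph{admissible} if
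\begin{equation}\label{adm}
|c|>1\quad\text{and}\quad(2N-1)(|c|-1)>8 .
\end{equation}
In particular, $(c,\infty)$ is admissible for every $|c|>1$. For admissible pairs, the semigroup $e^{-t\LL}$ on $N$-symmetric fields is constructed in Section \ref{linear}. We use the solution class of \cite{LZZ}.

\begin{definition}
An $L^3$ mild solution of \eqref{PNS} on $[0,T]$ with initial data $w_0\in L^3_N$ is a function $w\in C([0,T];L^3_N)\cap L^4(0,T;L^6_N)$ such that
\begin{equation}\label{mild}
w(t)=e^{-t\LL}w_0-\int_0^te^{-(t-\tau)\LL}\PP\nabla\cdot(w\otimes w)(\tau)\,d\tau .
\end{equation}
It is global if this holds for all $T>0$.
\end{definition}

Let $\Lambda(c,N)$ be the set of $z\in\mathbb C$ for which \eqref{LS} has a nonzero $N$-symmetric solution $(r^zU,r^{z-1}P)$ with $U,P$ smooth on $\Sp$. We call these numbers \emph{exponents}. Each vertical strip contains finitely many of them (Lemma \ref{Kon}). Put
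\[
\beta(c,N)=\min\Big(\{\re z:z\in\Lambda(c,N),\ \re z>-\tfrac12\}\cup\{\tfrac12\}\Big),\qquad
q_*(c,N)=\begin{cases}3/|\beta|,&\beta<0,\\ \infty,&\beta\ge0.\end{cases}
\]
Note that $q_*>6$. Our first theorem needs no smallness of the Landau solution.

\begin{theorem}\label{main}
Let $(c,N)$ be admissible. There are constants $\varepsilon_0,C>0$, depending only on $c$ and $N$, such that the following hold.

$(i)$ For every $w_0\in L^3_N$ there is $T>0$ such that \eqref{PNS} has a unique $L^3$ mild solution on $[0,T]$.

$(ii)$ If $\|w_0\|_3<\varepsilon_0$, this solution is global, and
\[
\sup_{t\ge0}\|w(t)\|_3+\|w\|_{L^4(0,\infty;L^6)}\le C\|w_0\|_3,\qquad\lim_{t\to\infty}\|w(t)\|_3=0 .
\]

$(iii)$ For $3<q<q_*(c,N)$, and also for $q=\infty$ if $\beta(c,N)>0$, the solution in $(ii)$ satisfies
\begin{equation}\label{decay}
\|w(t)\|_q\le C(c,N,q)\,t^{\frac3{2q}-\frac12}\|w_0\|_3\qquad\text{for all }t>0 .
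\end{equation}
\end{theorem}

\subsection{The range of $q$}
The restriction $q<q_*$ cannot be relaxed.

\begin{theorem}\label{sharp}
Let $(c,N)$ be admissible with $\beta(c,N)<0$, and let $t>0$. For all $w_0$ in an open dense subset of $\{w_0\in L^3_N:\|w_0\|_3<\varepsilon_0\}$, the solution satisfies $w(t)\notin L^{q_*}(B_1)$. In particular $\|w(t)\|_q=\infty$ for all $q\in[q_*,\infty]$.
\end{theorem}

Being open and dense, this subset contains arbitrarily small smooth data with compact support. Both signs of $\beta$ occur.

\begin{theorem}\label{asym}
As $|c|\to\infty$,
\[
\beta(c,1)=-\frac7{15c^2}+O(c^{-4}),\qquad \beta(c,N)=\frac8{5c^2}+O(c^{-4})\quad(2\le N\le\infty).
\]
Hence $q_*(c,1)=\frac{45}7c^2+O(1)$. For $N\ge2$ and $|c|$ larger than an absolute constant, \eqref{decay} holds for all $3<q\le\infty$.
\end{theorem}

\begin{remark}
For general perturbations, the threshold $\tilde c_q$ of \cite{LZZ} therefore cannot be chosen independently of $q$. The least threshold above which \eqref{decay} holds is $\sqrt{7q/45}\,(1+O(1/q))$ as $q\to\infty$, and $L^\infty$ decay fails for every sufficiently large $|c|$.
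\end{remark}

\begin{remark}
We do not settle stability without symmetry for $1<|c|\le9$. At the linear level, only the finitely many azimuthal modes $1\le|n|\le\frac12+\frac4{|c|-1}$ are left untreated. We determine the sign of $\beta$ only for large $|c|$. The explicit constant in the decay estimate of \cite{LZZ}, and their bound on $\nabla|w|^{3/2}$, are not claimed in our larger range of $c$.
\end{remark}

\noindent\textbf{Scheme of the proof and organization of the paper.}
Section \ref{nonlinear} derives Theorem \ref{main} from linear estimates by Kato's method \cite{Ka}. These estimates are proved in Section \ref{linear}, which has two main steps. The first is a weighted inequality for the stream function, valid for all $c>1$, which excludes exponents on the line $\re z=-\frac12$. The second is an average over dilations, which turns this inequality into injectivity of $1+\LL$. Theorem \ref{sharp} is proved in Section \ref{secsharp} and Theorem \ref{asym} in Section \ref{secasym}. The computation there is a second-order perturbation of the kind carried out in \cite{JS}, at a different exponent. Its outcome was suggested by the terms of order $R^2\log R$ in the formal expansions of Proudman and Pearson \cite{PP} and Brenner and Cox \cite{BC} for flow past a body at small Reynolds number $R$. Those expansions are not used in the proof.

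\medskip
\noindent\textbf{Notations.}

$\bullet$ $\|\cdot\|_p$ is the norm of $L^p(\R^3)$, $B_\rho(x)$ is an open ball, and $B_\rho=B_\rho(0)$.

$\bullet$ $\chi\in C_c^\infty(B_2)$ is a radial function equal to $1$ on $B_1$.

$\bullet$ Fields are complex valued in the linear theory. A prime denotes $d/d\mu$.

$\bullet$ Constants $C$ may depend on $c$, $N$ and the Lebesgue or weight exponents.

$\bullet$ Since $v_{-c}(x)=-v_c(-x)$, we assume $c>1$ from now on, and we write $v=v_c$.

\section{Proof of Theorem \ref{main}}\label{nonlinear}

The following lemma is proved in Section \ref{linear}.

\begin{lemma}\label{LpLq}
Let $(c,N)$ be admissible. Then $-\LL$ generates a bounded analytic semigroup on $L^2_N$. Let $2\le p\le4$ and $p\le q<q_*$, where $q=\infty$ is also allowed if $\beta>0$. The operators $e^{-t\LL}$ and $e^{-t\LL}\PP\nabla\cdot$ extend by density to $f\in L^p_N$ and to $N$-symmetric tensors $F\in L^p$, and
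\begin{equation}\label{semi}
\|e^{-t\LL}f\|_q\le Ct^{-\frac32(\frac1p-\frac1q)}\|f\|_p,\qquad
\|e^{-t\LL}\PP\nabla\cdot F\|_q\le Ct^{-\frac12-\frac32(\frac1p-\frac1q)}\|F\|_p .
\end{equation}
They are norm continuous in $t>0$, and $e^{-t\LL}$ is strongly continuous on $L^3_N$ for $t\ge0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
For $0<T\le\infty$, let $E_T$ be the space of continuous $L^6_N$-valued functions of $t\in(0,T]$, $t<\infty$, such that $t^{1/4}\|w(t)\|_6\to0$ as $t\to0$ and
\[
\|w\|_{E_T}=\sup_tt^{1/4}\|w(t)\|_6+\|w\|_{L^4(0,T;L^6)}<\infty .
\]
Write \eqref{mild} as $w=a+Q(w,w)$, with $a(t)=e^{-t\LL}w_0$ and $Q$ bilinear.

By \eqref{semi}, the sublinear map $w_0\mapsto\|a(\cdot)\|_6$ is of weak types $(2,2)$ and $(4,8)$. As in \cite{Gi}, the Marcinkiewicz theorem shows that it is of strong type $(3,4)$; here we first compose with the projection onto $L^p_N$. Thus $\|a\|_{E_\infty}\le C_1\|w_0\|_3$. Approximating $w_0$ by elements of $L^2_N\cap L^4_N$, we also get
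\begin{equation}\label{alim}
\lim_{T\to0}\|a\|_{E_T}=0,\qquad\lim_{t\to\infty}\big(\|a(t)\|_3+t^{1/4}\|a(t)\|_6\big)=0 .
\end{equation}
For $3\le q<q_*$, \eqref{semi} with $p=3$ gives
\begin{equation}\label{Q}
\|Q(w_1,w_2)(t)\|_q\le C\int_0^t(t-\tau)^{-1+\frac3{2q}}\|w_1(\tau)\|_6\|w_2(\tau)\|_6\,d\tau .
\end{equation}
Take $q=6$. By the Hardy--Littlewood--Sobolev inequality, $Q$ is a bounded bilinear map on $L^4(0,T;L^6)$. Since $\int_0^t(t-\tau)^{-3/4}\tau^{-1/2}d\tau=Ct^{-1/4}$, it is also bounded on $E_T$. Both bounds hold with a constant $C_2$ independent of $T$.

If $4C_2\|a\|_{E_T}<1$, the contraction principle gives a solution with $\|w\|_{E_T}\le2\|a\|_{E_T}$. It is a convergent power series in $a$, so it depends real-analytically on $w_0$. The condition holds for small $T$ by \eqref{alim}, and for $T=\infty$ if $\|w_0\|_3<\varepsilon_0:=(4C_1C_2)^{-1}$. By \eqref{Q} with $q=3$, $\|Q(w,w)(t)\|_3\le C\|w\|_{E_t}^2$. Together with the continuity statements of Lemma \ref{LpLq}, this shows that $w$ is continuous in $L^3_N$ down to $t=0$, and it gives the bound in $(ii)$. Uniqueness follows from the $L^4L^6$ bound for $Q$, applied on successive intervals on which the two solutions have small $L^4L^6$ norm.

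Let $\|w_0\|_3<\varepsilon_0$ and $A=\limsup_{t\to\infty}t^{1/4}\|w(t)\|_6$. Substitute $\tau=t\sigma$ in \eqref{Q}, and use \eqref{alim} and Fatou's lemma. This gives $A\le C_2A^2$ and $\limsup_{t\to\infty}\|w(t)\|_3\le CA^2$. Since $C_2A\le\frac12$, we get $A=0$, which proves $(ii)$.

For finite $q$, \eqref{decay} follows from \eqref{semi}, \eqref{Q} and $\|w(\tau)\|_6\le C\tau^{-1/4}\|w_0\|_3$. If $\beta>0$, we use \eqref{decay} with $q=8$ and \eqref{semi} with $p=4$ to obtain
\[
\|Q(w,w)(t)\|_\infty\le C\|w_0\|_3^2\int_0^t(t-\tau)^{-7/8}\tau^{-5/8}d\tau=Ct^{-1/2}\|w_0\|_3^2 .
\]
This gives the case $q=\infty$.
\end{proof}

\section{The linear operator $\LL$}\label{linear}

Throughout this section $(c,N)$ is admissible and all fields are $N$-symmetric.

\subsection{Homogeneous solutions}
Apply the left-hand sides of \eqref{LS} to $(r^zU,r^{z-1}P)$ and restrict to $r=1$. This defines an operator pencil
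\[
\mathcal A(z):H^2(\Sp)\times H^1(\Sp)\to L^2(\Sp)\times H^1(\Sp).
\]
A \emph{power-log solution} with exponent $z$ is a solution of \eqref{LS} given by finite sums $u=r^z\sum_j(\log r)^jU_j$, $\varpi=r^{z-1}\sum_j(\log r)^jP_j$. The Stokes system is elliptic in the sense of Douglis and Nirenberg, and the terms containing $v$ are of lower order on $\Sp$. Hence $\mathcal A$ is elliptic with a parameter, and Kondrat'ev's theory applies for every $c>1$. We quote what we need from it; see \cite{Ko}, \cite[Chapter 3]{NP}, and \cite{KMR} for the Stokes pencil. Set
\[
\|f\|_{(\gamma)}=\|r^{-\gamma-3/2}f\|_2,\qquad[f,d]_\gamma=\|f\|_{(\gamma-2)}+\|d\|_{(\gamma-1)}+\|\nabla d\|_{(\gamma-2)} .
\]

\begin{lemma}\label{Kon}
$(a)$ The operator $\mathcal A(z)$ is Fredholm of index zero, and it is invertible exactly when $z\notin\Lambda(c,N)$. Each vertical strip contains finitely many exponents, and they are bounded uniformly for $c\ge2$. The power-log solutions with exponent $z$ form a finite-dimensional space, whose dimension is the algebraic multiplicity of $z$.

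$(b)$ Let $\gamma\ge-\frac12$, and suppose that there is no exponent with $\re z\in\{-\frac12,\gamma\}$. Let $(u,\varpi)$ solve \eqref{LS} with right-hand sides $(f,d)$ in place of $(0,0)$. Assume that $u/r,\nabla u,\varpi\in L^2(\R^3)$ and $[f,d]_{-1/2}+[f,d]_\gamma<\infty$. Then there is a sum $\Phi$ of power-log solutions with exponents in $-\frac12<\re z<\gamma$ such that
\[
\|u-\Phi\|_{(\gamma)}+\|\nabla(u-\Phi)\|_{(\gamma-1)}+\|\Phi\|_{L^2(B_1)}\le C\big([f,d]_{-1/2}+[f,d]_\gamma\big).
\]
\end{lemma}

\subsection{Inequalities on the sphere}
We use three nonnegative functions of $\mu\in[-1,1]$:
\[
h=c-\mu,\qquad k=\frac{c^2-1}h,\qquad m=\frac{1-\mu^2}h .
\]
They satisfy
\begin{equation}\label{hkm}
h+k+m=2c,\qquad h'=-1,\qquad k'=\frac kh,\qquad m'=\frac{h-k}h,\qquad(hm)'=h-k-m .
\end{equation}
With $\nu=k-c\in[-1,1]$ we have $k-h=\mu+\nu$, so that $r^2|v|^2=4(1+2\mu\nu+\nu^2)/h^2$. Therefore
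\begin{equation}\label{vbound}
r|v|\le\frac4{c-1}.
\end{equation}

Let $s\in\mathbb C$, and let $G\in C^\infty[-1,1]$ satisfy $G(\pm1)=0$. Put $Y=-G''-s(s+1)G/(1-\mu^2)$ and
\begin{equation}\label{As}
\begin{split}
A_sG={}&-(1-\mu^2)Y''+4\mu Y'-s(s-3)Y\\
&+2mY'+2(s-3)\Big(\frac kh-1\Big)Y+\frac{12k}{h^3}\big(hG'+(s+1)G\big).
\end{split}
\end{equation}
As we shall see, this is the linearized vorticity operator acting on the stream function $r^{s+1}G$. The next lemma takes the place of the smallness assumption.

\begin{lemma}\label{key}
For every $c>1$ and $s=\frac12+i\xi$ with $\xi\in\R$,
\[
\re\Big[(\bar s+3)\int_{-1}^1A_sG\;h\bar G\,d\mu\Big]\ge\frac38\int_{-1}^1\frac{|G|^2}h\,d\mu .
\]
\end{lemma}

\begin{proof}
All integrals are over $(-1,1)$. Let $\Omega=(1-\mu^2)Y$ and $\kappa=s(1-s)h+4c+2(s-3)k$. Then
\[
hA_sG=-h\Omega''+2\Omega'+\kappa Y+12kh^{-2}\big(hG'+(s+1)G\big).
\]
Since $G$, $\Omega$ and $m$ vanish at $\pm1$, no boundary terms occur below. Integration by parts gives
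\begin{align*}
\int(-h\Omega''+2\Omega')\bar G&=-\int h\Omega\bar G''=\int h^2m|G''|^2-s(s+1)\int\big(h|G'|^2-G\bar G'\big),\\
\int\kappa Y\bar G&=\int\Big(\kappa|G'|^2+\kappa'G'\bar G-\frac{s(s+1)\kappa}{hm}|G|^2\Big).
\end{align*}
The total coefficient of $G'\bar G$ is $\kappa'+12k/h=s^2-s+2(s+3)k/h$. Write $G'\bar G=\frac12(|G|^2)'+ij$, with $j$ real, and use $(k/h)'=2k/h^2$. We find that $I=\int A_sG\,h\bar G$ equals
\[
\begin{split}
I=\int\Big\{&h^2m|G''|^2+\big(4c-2s^2h+2(s-3)k\big)|G'|^2+2i\Big((s+3)\frac kh-s\Big)j\\
&+\Big(\frac{(10s+6)k}{h^2}-\frac{s(s+1)\kappa}{hm}\Big)|G|^2\Big\}.
\end{split}
\]
Multiplication by $\bar s+3=\frac72-i\xi$ makes the term containing $kj/h$ purely imaginary. By \eqref{hkm},
\[
\kappa=\tfrac94h-3k+2m+\xi^2h+2i\xi k,\qquad(\bar s+3)s(s+1)=\tfrac{21}8-\tfrac32\xi^2+i\big(\tfrac{25}4\xi+\xi^3\big).
\]
Taking real parts, we obtain
\begin{equation}\label{reI}
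\begin{split}
\re[(\bar s+3)I]={}&\frac72I_0+6\xi\int j+\xi^4\int\frac{\frac32h+2k}{hm}|G|^2\\
&+\xi^2\int\Big\{(5h+2k)|G'|^2+\Big(\frac{10k}{h^2}+\frac{\frac34h+8k+3m}{hm}\Big)|G|^2\Big\},
\end{split}
\end{equation}
where
\[
I_0=\int\Big\{h^2m|G''|^2+\big(\tfrac32h-3k+2m\big)|G'|^2+\big(11km-\tfrac{27}{16}h^2+\tfrac94hk-\tfrac32hm\big)\frac{|G|^2}{h^2m}\Big\}.
\]
Since $6|\xi j|\le4\xi^2h|G'|^2+\frac94|G|^2/h$, the lemma follows from \eqref{reI} once we show that
\begin{equation}\label{I0}
I_0\ge\frac34\int\frac{|G|^2}h .
\end{equation}

Expanding the square and integrating by parts with \eqref{hkm}, we have
\[
\int h^2m\Big|G''-\frac{G'}h+\frac{h+3k}{2h^2m}G\Big|^2
=\int\Big\{h^2m|G''|^2-4k|G'|^2+\big(\tfrac14(h+3k)^2+6km\big)\frac{|G|^2}{h^2m}\Big\}.
\]
Subtracting this nonnegative quantity from $I_0$ gives
\begin{equation}\label{I1}
I_0\ge\int\Big\{\big(\tfrac32h+k+2m\big)|G'|^2+\big(5km-\tfrac{31}{16}h^2+\tfrac34hk-\tfrac94k^2-\tfrac32hm\big)\frac{|G|^2}{h^2m}\Big\}.
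\end{equation}
Next, let $\omega\ge0$ and $\psi$ be smooth on $[-1,1]$, with $\psi>0$ in the interior and with at most simple zeros at the ends. Expanding $\int\omega|G'-\psi'G/\psi|^2\ge0$ gives Hardy's inequality
\begin{equation}\label{Hardy}
\int\omega|G'|^2\ge-\int\frac{(\omega\psi')'}\psi|G|^2 .
\end{equation}
The choices $(\omega,\psi)=(h,mh^{1/2})$, $(k,m)$ and $(m,h^{3/4})$ yield
\begin{align*}
\int h|G'|^2&\ge\int\big(2h^2-\tfrac14hm\big)\frac{|G|^2}{h^2m},\\
\int k|G'|^2&\ge\int\big(3k^2-hk\big)\frac{|G|^2}{h^2m},\\
\int m|G'|^2&\ge\int\big(\tfrac34m(h-k)+\tfrac3{16}m^2\big)\frac{|G|^2}{h^2m}.
\end{align*}
Inserting these in \eqref{I1}, we get $I_0\ge\int D|G|^2/(h^2m)$, where
\begin{align*}
D&=\tfrac{17}{16}h^2-\tfrac14hk+\tfrac34k^2+\tfrac72km-\tfrac38hm+\tfrac38m^2\\
&=\tfrac34hm+\big(\tfrac14h-\tfrac12k\big)^2+\big(h-\tfrac9{16}m\big)^2+\tfrac12k^2+\tfrac72km+\tfrac{15}{256}m^2\ \ge\ \tfrac34hm .
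\end{align*}
This proves \eqref{I0}.
\end{proof}

Every $N$-symmetric divergence-free field is the sum of three such fields, of the following types:
\begin{itemize}
\item[(I)] axisymmetric without swirl;
\item[(II)] axisymmetric and parallel to $e_\phi$;
\item[(III)] with zero average over the rotations about the axis (absent if $N=\infty$).
\end{itemize}
Since $v$ is invariant under these rotations and under reflections in planes containing the axis, $\LL$ and \eqref{LS} preserve the types. Define
\[
Mu=hu+e_r\int_\mu^1u_r(r,\tilde\mu)\,d\tilde\mu\ \ \text{(type I)},\qquad Mu=h^2u\ \ \text{(type II)},\qquad Mu=u\ \ \text{(type III)}.
\]
A field of type I with zero flux through the spheres $r=\text{const}$ can be written as
\[
u=\curl\frac{\Psi e_\phi}{r\sin\theta}=-\frac{\Psi_\mu}{r^2}e_r-\frac{\Psi_r}{r\sin\theta}e_\theta,\qquad\Psi=r^2\int_\mu^1u_r\,d\tilde\mu,
\]
and $Mu$ is then the field with stream function $h\Psi$. Thus $Mu$ is divergence free in all three cases. The operator $M$ acts on each sphere separately, and it is bounded on $L^2(\Sp)$ and $H^1(\Sp)$. By Hardy's inequality in $\R^3$, it is bounded on
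\[
V=H^1(\R^3)\cap L^2_N .
\]

Let $\re z=-\frac12$. For $u=r^zU$ and $\varphi=r^zW$ with $U,W\in H^1(\Sp)$, put
\[
a_z(U,W)=\int_{\Sp}\Big(\nabla u:\nabla\bar\varphi+\big((v\cdot\nabla)u+(u\cdot\nabla)v\big)\cdot\bar\varphi\Big).
\]
The divergence of a field homogeneous of degree $-2$ has integral zero over $\Sp$. We may therefore integrate by parts in $a_z$ as we would in $\R^3$.

\begin{lemma}\label{sphere}
Let $\re z=-\frac12$ and $0\ne U\in H^1(\Sp)$, and let $u=r^zU$ be divergence free. If $u$ is of type {\rm I}, then $\re[(\bar z+4)a_z(U,MU)]>0$. If $u$ is of type {\rm II} or {\rm III}, then $\re a_z(U,MU)>0$.
\end{lemma}

\begin{proof}
We prove lower bounds that pass to limits in $H^1(\Sp)$, so we may assume that $U$ is smooth. Indeed, averaging over $SO(3)$ against a conjugation-invariant approximate identity preserves the type and the divergence condition. Let $s=z+1=\frac12+i\xi$.

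\emph{Type I.} The flux vanishes because $z\neq-2$. Hence $\Psi=r^{s+1}G(\mu)$ with $G$ smooth and $G(\pm1)=0$. With $\varrho=r\sin\theta$, we have $\curl u=\varrho\eta e_\phi$ and $\curl v=\varrho\eta_0e_\phi$, where $\eta=r^{s-3}Y$ and $\eta_0=4(c^2-1)(rh)^{-3}$. The axisymmetric vorticity identity reads
\[
\curl\big(-\Delta u+(v\cdot\nabla)u+(u\cdot\nabla)v\big)
=\varrho\Big(-\big(\Delta+\tfrac2\varrho\partial_\varrho\big)\eta+v\cdot\nabla\eta+u\cdot\nabla\eta_0\Big)e_\phi .
\]
By \eqref{As}, the right-hand side is $\varrho r^{s-5}(A_sG)e_\phi$. Since $Mu=\curl(h\Psi e_\phi/\varrho)$, integration by parts gives $a_z(U,MU)=2\pi\int A_sG\,h\bar G\,d\mu$. Now apply Lemma \ref{key}.

\emph{Type II.} Write $\varrho u=r^sg(\mu)e_\phi$, where $g(\pm1)=0$. Then
\[
\varrho\big(-\Delta u+(v\cdot\nabla)u+(u\cdot\nabla)v\big)=r^{s-2}\Big(-(1-\mu^2)g''+2mg'+s\big(\tfrac{2k}h-s-1\big)g\Big)e_\phi .
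\]
Consequently
\[
a_z(U,h^2U)=2\pi\int\Big(h^2|g'|^2+\big(2s(c^2-1)-s(s+1)h^2\big)\frac{|g|^2}{1-\mu^2}\Big)d\mu .
\]
By \eqref{Hardy} with $(\omega,\psi)=(1,1-\mu^2)$, we have $\int h^2|g'|^2=\int|(hg)'|^2\ge2\int|hg|^2/(1-\mu^2)$. Since $\re s(s+1)\le\frac34$, it follows that $\re a_z(U,h^2U)\ge\frac54\|hU\|_{L^2(\Sp)}^2$.

\emph{Type III.} The azimuthal numbers $n$ present in $u$ satisfy $|n|\ge N$, and those of its Cartesian components are $n$ and $n\pm1$. These components therefore contain only spherical harmonics of degree at least $N-1$. Hence
\[
\int_{\Sp}|\nabla u|^2\ge\big(|z|^2+N(N-1)\big)\int_{\Sp}|u|^2\ge\big(N-\tfrac12\big)^2\int_{\Sp}|u|^2 .
\]
Integration by parts and \eqref{vbound} give
\[
\re a_z(U,U)=\int_{\Sp}|\nabla u|^2-\re\int_{\Sp}v\cdot(u\cdot\nabla)\bar u\ge\Big(1-\frac8{(2N-1)(c-1)}\Big)\int_{\Sp}|\nabla u|^2,
\]
which is positive by \eqref{adm}.
\end{proof}

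\subsection{The resolvent in the energy space}
We identify the dual space $V'$ with the divergence-free $N$-symmetric fields in $H^{-1}(\R^3)$. By Hardy's inequality, $\LL:V\to V'$ is bounded.

\begin{proposition}\label{resolvent}
There is no exponent with $\re z=-\frac12$. For every $\lambda\in\mathbb C\setminus(-\infty,0]$, the operator $\lambda+\LL:V\to V'$ is an isomorphism.
\end{proposition}

\begin{proof}
\emph{Step 1: the stationary estimate.} Suppose that $(r^zU,r^{z-1}P)$ solves \eqref{LS} with $\re z=-\frac12$. Each of its three parts satisfies $a_z(U,MU)=0$. By Lemma \ref{sphere}, $U=0$, and then $P=0$. This is the first assertion.

Given $w\in V$, let $u_0\in\dot H^1$ solve $-\Delta u_0=\LL w$. Then $w-u_0$ solves \eqref{LS}, with a pressure in $L^2$, and with right-hand sides $f=-(v\cdot\nabla)u_0-(u_0\cdot\nabla)v$ and $d=0$. Since $\|rf\|_2\le C\|\nabla u_0\|_2$, Lemma \ref{Kon}$(b)$ with $\gamma=-\frac12$ gives
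\begin{equation}\label{stat}
\|\nabla w\|_2\le C\|\LL w\|_{\dot H^{-1}} .
\end{equation}

\emph{Step 2: the index is zero.} Fix $\lambda\notin(-\infty,0]$. Suppose that $w_n\rightharpoonup0$ in $V$ and $g_n=(\lambda+\LL)w_n\to0$ in $V'$. The tensors $F_n=v\otimes w_n+w_n\otimes v$ are bounded in $L^2$. By Rellich's theorem and the decay of $v$, they tend to zero in $L^1(B_1)$ and in $L^2(\R^3\setminus B_1)$. So their Fourier transforms tend to zero in $L^2_{\rm loc}$, and
\[
w_n=(\lambda-\Delta)^{-1}(g_n-\PP\nabla\cdot F_n)\to0\quad\text{in }L^2 .
\]
It follows that $\LL w_n\to0$ in $\dot H^{-1}$. Indeed, for frequencies larger than $1$ we use $\LL w_n=g_n-\lambda w_n$, and for the others we use $\LL w_n=-\Delta w_n+\PP\nabla\cdot F_n$. By \eqref{stat}, $w_n\to0$ in $V$.

Thus $\lambda+\LL$ has closed range and finite-dimensional kernel. This remains true as $1/c$ decreases to $0$, because \eqref{adm} persists. The operator depends on $1/c$ continuously in norm, and at $1/c=0$ it is the isomorphism $\lambda-\Delta$. The index of semi-Fredholm operators is locally constant, so $\lambda+\LL$ is Fredholm of index zero.

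\emph{Step 3: $1+\LL$ is injective.} Let $\hat w(z)=\int_0^\infty r^{-z-1}w(r\,\cdot)\,dr$ be the Mellin transform, and let $\xi=\im z$. For $w,\varphi\in V$, Plancherel's theorem in the variable $\log r$ gives
\begin{equation}\label{Pl}
2\pi\langle w+\LL w,\varphi\rangle=\int_{\re z=-3/2}\big(\hat w(z),\hat\varphi(z)\big)_{L^2(\Sp)}\,d\xi+\int_{\re z=-1/2}a_z\big(\hat w(z),\hat\varphi(z)\big)\,d\xi .
\end{equation}
The pairings are antilinear in the second argument. The fields $r^z\hat w(z)$ are divergence free, and $M$ commutes with the Mellin transform.

Let $w+\LL w=0$. We may assume that $w$ is of a single type. For types II and III, take $\varphi=Mw$ in \eqref{Pl}; Lemma \ref{sphere} gives $w=0$. For type I, take
\[
\varphi=Mw^\sharp,\qquad w^\sharp(x)=\int_0^\infty\frac{t^5}{(1+t^2)^{9/2}}\,w(tx)\,dt .
\]
The integral converges in $V$. We have $\hat\varphi(z)=\Theta(z)M\hat w(z)$, where
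\[
\Theta(z)=\int_0^\infty\frac{t^{z+5}}{(1+t^2)^{9/2}}\,dt=\frac{\Gamma(3+\frac z2)\,\Gamma(\frac32-\frac z2)}{2\Gamma(\frac92)} .
\]
The kernel was chosen so that
\[
2\Gamma(\tfrac92)\,\Theta(z)=\begin{cases}|\Gamma(\frac94+\frac{i\xi}2)|^2,&\re z=-\frac32,\\[3pt] \frac12(z+4)\,|\Gamma(\frac74+\frac{i\xi}2)|^2,&\re z=-\frac12.\end{cases}
\]
By Lemma \ref{sphere}, the second integral in \eqref{Pl} has nonnegative real part. In the first integral, put $U=\hat w(z)$ and $G=\int_\mu^1U_r\,d\tilde\mu$. Then $U_r=-G'$ and $G(\pm1)=0$, so
\[
\re(U,MU)_{L^2(\Sp)}=\int_{\Sp}h|U|^2-2\pi\re\int_{-1}^1G'\bar G\,d\mu=\int_{\Sp}h|U|^2 .
\]
Since $\Theta>0$ on this line, we conclude that $w=0$.

\emph{Step 4.} By Steps 2 and 3, $1+\LL$ is invertible. By the analytic Fredholm theorem, the set of $\lambda\in\mathbb C\setminus(-\infty,0]$ at which $\lambda+\LL$ is not invertible is discrete. By scaling, this set is invariant under multiplication by positive numbers. Hence it is empty.
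\end{proof}

\subsection{Estimates in $L^q$}
Write $\mathcal R(\lambda)=(\lambda+\LL)^{-1}$ and $\mathcal R_0(\lambda)=(\lambda-\Delta)^{-1}$, so that
\[
\mathcal R(\lambda)=\mathcal R_0(\lambda)-\mathcal R(\lambda)\mathcal B\mathcal R_0(\lambda).
\]
Let $2\le p\le4$, $|\lambda|=1$ and $|\arg\lambda|\le\frac{3\pi}4$. Both $\mathcal R_0(\lambda)$ and $\mathcal R_0(\lambda)\PP\nabla\cdot$ are bounded from $L^p$ to $W^{1,p}$. Moreover $\|u/r\|_2\le C\|u\|_{W^{1,p}}$, by Hardy's inequality in $B_1$ and H\"older's inequality outside. So $\mathcal B$ is bounded from $W^{1,p}$ to $H^{-1}$. By Proposition \ref{resolvent}, $\mathcal R(\lambda)$ and $\mathcal R(\lambda)\PP\nabla\cdot$ extend to uniformly bounded maps
\begin{equation}\label{Rmap}
L^p\longrightarrow W^{1,p}+H^1\subset L^p\cap L^6 .
\end{equation}
By scaling, for $p\le q\le6$ and all $\lambda\ne0$ with $|\arg\lambda|\le\frac{3\pi}4$,
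\begin{equation}\label{Rest}
\|\mathcal R(\lambda)f\|_q\le C|\lambda|^{-1+\frac32(\frac1p-\frac1q)}\|f\|_p,\qquad
\|\mathcal R(\lambda)\PP\nabla\cdot F\|_q\le C|\lambda|^{-\frac12+\frac32(\frac1p-\frac1q)}\|F\|_p .
\end{equation}
To go beyond $q=6$ we need the behavior at the origin.

\begin{lemma}\label{origin}
Let $-\frac12<\gamma<\frac12$, and suppose that no exponent has real part $\gamma$. Let $g\in L^4_N$ and $u=\mathcal R(1)g$. There is a sum $\Phi$ of power-log solutions with exponents in $-\frac12<\re z<\gamma$ such that
\[
\|\Phi\|_{L^2(B_1)}+\sup_{0<r\le1/2}r^{-\gamma}|u-\Phi|+\sup_{r\ge1/2}|u|\le C\|g\|_4 .
\]
\end{lemma}

\begin{proof}
By \eqref{Rmap}, $\|u\|_4+\|u\|_{H^1(B_2)}\le C\|g\|_4$. The field $u$ solves \eqref{LS} in $\R^3$ with right-hand sides $(g-u,0)$. Normalizing the pressure to have mean zero on $B_2$, we get $\|\varpi\|_{L^2(B_2)}\le C\|g\|_4$. The pair $(\chi u,\chi\varpi)$ has right-hand sides
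\[
f=\chi(g-u)-2(\nabla\chi\cdot\nabla)u-u\Delta\chi+(v\cdot\nabla\chi)u+\varpi\nabla\chi,\qquad d=u\cdot\nabla\chi .
\]
Here $f\in L^2$ is supported in $B_2$, and $d\in H^1$ is supported in $B_2\setminus B_1$. Since $\gamma<\frac12$, we have $[f,d]_{-1/2}+[f,d]_\gamma\le C\|g\|_4$. Lemma \ref{Kon}$(b)$ provides $\Phi$ with $\|\Phi\|_{L^2(B_1)}+\|\chi u-\Phi\|_{(\gamma)}\le C\|g\|_4$.

Suppose that $\tilde u$ solves \eqref{LS} with right-hand sides $(\tilde f,0)$ in a ball $B_\rho(x)$, $\rho\le|x|/2$. After rescaling this ball to unit size, $v$ and its derivatives are uniformly bounded. The interior estimates for the Stokes system, in the form without pressure \cite{ST}, then give
\[
|\tilde u(x)|\le C\rho^{-3/2}\|\tilde u\|_{L^2(B_\rho(x))}+C\rho^{5/4}\|\tilde f\|_{L^4(B_\rho(x))} .
\]
If $|x|\le\frac12$, apply this to $u-\Phi$ with $\rho=|x|/2$. Otherwise apply it to $u$ with $\rho=\frac14$.
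\end{proof}

\begin{proof}[Proof of Lemma \ref{LpLq}]
By \eqref{Rest} with $p=q=2$, the part of $\LL$ in the Hilbert space $L^2_N$ is sectorial, hence densely defined, and $-\LL$ generates a bounded analytic semigroup. It is given by
\[
e^{-t\LL}=\frac1{2\pi i}\int_{\mathcal C}e^{\lambda t}\mathcal R(\lambda)\,d\lambda,\qquad\mathcal C=\partial\{|\lambda|>1/t,\ |\arg\lambda|<\tfrac{3\pi}4\},
\]
with $\mathcal C$ oriented upwards. This formula and \eqref{Rest} give \eqref{semi}, and norm continuity in $t>0$, for $q\le6$. Strong continuity in $L^3_N$ holds for data in $L^2_N\cap L^4_N$ by interpolation, and then for all data by density.

Inserting the factor $1-\lambda$ in the integral shows that
\begin{equation}\label{factor}
e^{-\LL}=\mathcal R(1)T,\quad\text{where $T=(1+\LL)e^{-\LL}$ and $T\PP\nabla\cdot$ are bounded from $L^p$ to $L^4_N$.}
\end{equation}
Now let $6<q<q_*$, or let $q=\infty$ and $\beta>0$. Choose $\gamma$ with $-3/q<\gamma<\beta$. Then $\Phi=0$ in Lemma \ref{origin}, which together with \eqref{Rmap} shows that $\mathcal R(1):L^4_N\to L^q$ is bounded. By \eqref{factor}, \eqref{semi} holds for $t=1$, and it follows for all $t$ by scaling. Norm continuity follows from the semigroup property.
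\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{secsharp}

The scaling $w_0\mapsto\rho\,w_0(\rho\,\cdot)$ is an isometry of $L^3_N$, so it suffices to treat $t=1$.

\emph{Step 1: the singular part.} Let $\mathcal S$ be the span of the velocity fields of power-log solutions with $\re z=\beta$. This space is nonzero, finite dimensional and invariant under dilations. No nonzero element of $\mathcal S$ belongs to $L^{q_*}(B_1)$. Indeed $\beta q_*=-3$, and the coefficient of the highest power of $\log r$ is $r^\beta$ times a nonzero almost periodic function of $\log r$.

Choose $\gamma\in(\beta,0)$ so that no exponent has real part in $(\beta,\gamma]$, and then $q_1$ with $\beta<-3/q_1<\gamma$. Thus $q_1>q_*$. Let
\[
Z=L^{q_1}(\R^3)\oplus\mathcal S,
\]
and let $\ell:Z\to\mathcal S$ be the projection. If $u\in Z$ and $\ell u\ne0$, then $u\notin L^{q_*}(B_1)$.

We have $r^\gamma\in L^{q_1}(B_1)$ and $\mathcal S\subset L^{q_1}(\R^3\setminus B_{1/2})$. By Lemma \ref{origin} and \eqref{Rmap}, $\mathcal R(1):L^4_N\to Z$ is therefore bounded. By \eqref{factor}, $e^{-\LL}$ and $e^{-\LL}\PP\nabla\cdot$ are bounded from $L^3$ to $Z$. For $0<t\le1$, the dilation $u\mapsto u(\cdot/\sqrt t)$ has norm $t^{3/(2q_1)}$ on $L^{q_1}$. On $\mathcal S$ its norm is at most $Ct^{-\beta/2}(1+|\log t|)^C\le Ct^{3/(2q_1)}$. Scaling thus gives
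\begin{equation}\label{Zest}
\|e^{-t\LL}\PP\nabla\cdot F\|_Z\le Ct^{-1+\frac3{2q_1}}\|F\|_3,\qquad0<t\le1 .
\end{equation}

\emph{Step 2: $\ell e^{-\LL}$ does not vanish on $L^3_N$.} Suppose that it does. Then $e^{-\LL}:L^3_N\to L^{q_1}$ is bounded, and by scaling $\|e^{-t\LL}f\|_{q_1}\le Ct^{\frac3{2q_1}-\frac12}\|f\|_3$. Hence $\mathcal R(1)=\int_0^\infty e^{-t}e^{-t\LL}dt$ maps $L^2_N\cap L^3_N$ into $L^{q_1}$.

Take a nonzero homogeneous solution $(\Phi,\varpi)$ of \eqref{LS} whose exponent $z$ has real part $\beta$. Since $\curl(\Phi\times x)=(z+2)\Phi$, the field
\[
u=(z+2)^{-1}\curl(\chi\,\Phi\times x)
\]
is compactly supported and equals $\Phi$ in $B_1$. Because $\beta>-\frac12$, we have $u\in V$ and $\varpi\in L^2(B_2)$. A point has zero $H^1$-capacity, so \eqref{LS} holds across the origin. Thus $\LL u=\PP f$ for some $f\in C_c^\infty$, and $u+\LL u\in L^2_N\cap L^3_N$. It follows that $u\in L^{q_1}$, which contradicts $\Phi\notin L^{q_*}(B_1)$. By linearity, $\ell e^{-\LL}$ does not vanish on real fields either.

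\emph{Step 3: the nonlinear solution.} By \eqref{Zest}, $(w_1,w_2)\mapsto Q(w_1,w_2)(1)$ is a bounded bilinear map from $E_\infty\times E_\infty$ to $Z$. Hence $w(1)\in Z$, and by Section \ref{nonlinear} the map
\[
w_0\longmapsto\ell\,w(1)=\ell e^{-\LL}w_0+\ell\,Q(w,w)(1)
\]
is real-analytic on the ball $\|w_0\|_3<\varepsilon_0$. By Step 2 its derivative at $0$ is nonzero. Its zero set is therefore closed and has empty interior. Outside this set, $w(1)\notin L^{q_*}(B_1)$. \qed

\section{Proof of Theorem \ref{asym}}\label{secasym}

Let $\epsilon=1/c$. The field $v$ and the pencil $\mathcal A(z)$ are analytic in $\epsilon$ near $0$. From \eqref{vc},
\[
v=\epsilon v_1+\epsilon^2v_2+O(\epsilon^3/r),\qquad rv_1=2e_1+2\mu e_r,\qquad rv_2=2\mu e_1+(4\mu^2-2)e_r .
\]

\emph{Step 1: the exponents in the strip $|\re z|\le\frac12$.} We first work with $N=1$. For $\epsilon=0$, a power-log solution with exponent in this strip satisfies $u=o(r^{-1})$ and $|\nabla u|+|\varpi|=o(r^{-2})$ at the origin. So it solves the Stokes system in $\R^3$ and is smooth. This forces $u$ to be constant and $\varpi=0$. Hence $0$ is the only exponent in the strip, and its algebraic multiplicity is three. The eigenvectors $e_1$ and $e_2\pm ie_3$ have azimuthal numbers $n=0$ and $n=\pm1$.

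The pencil preserves the azimuthal number. We apply Lemma \ref{Kon}$(a)$ and the stability of the total algebraic multiplicity under small perturbations \cite{GS}. For small $\epsilon$, the exponents in the strip are $z_0(\epsilon)$ and $z_{\pm1}(\epsilon)$, each of them simple within its azimuthal number. They and their eigenvectors are therefore analytic in $\epsilon$.

Complex conjugation composed with the reflection $x_3\mapsto-x_3$ preserves $n$, so each $z_n$ is real. Conjugation alone then gives $z_{-1}=z_1$. The map $u(x)\mapsto-u(-x)$ preserves $n$ and changes $\epsilon$ into $-\epsilon$, so each $z_n$ is even in $\epsilon$. In particular $z_n=O(\epsilon^2)$. For $N\ge2$, only the eigenvector with $n=0$ is $N$-symmetric. Hence
\begin{equation}\label{betas}
\beta(c,1)=\min(z_0,z_1),\qquad\beta(c,N)=z_0\quad(N\ge2).
\end{equation}

\emph{Step 2: the first correction.} Let $(z,e)$ be $(z_0,e_1)$ or $(z_1,e_2)$. Taking real parts, we obtain a real solution of \eqref{LS} whose restriction to $\Sp$ satisfies $u=e+\epsilon u_1+O(\epsilon^2)$ and $\varpi=O(\epsilon)$. Since $z=O(\epsilon^2)$, the $0$-homogeneous extension of $u_1$ solves the Stokes system with force $-(e\cdot\nabla)v_1$. The field $W=\frac32re_1-\frac12x_1e_r$ satisfies $\nabla\cdot W=0$ and $\Delta W=v_1$. By Step 1, up to a constant vector,
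\begin{equation}\label{u1}
u_1=(e\cdot\nabla)W=\tfrac32\alpha e_1-\tfrac12\big(\tau e_r+\mu e-\mu\alpha e_r\big),\qquad\text{where }\alpha=e\cdot e_r,\ \ \tau=e\cdot e_1 .
\end{equation}

\emph{Step 3: the solvability condition.} The Stokeslet $K=(e+\alpha e_r)/r$, with pressure $2\alpha/r^2$, solves the Stokes system away from the origin. Its symmetric gradient is $\alpha r^{-2}(\mathrm{Id}-3e_r\otimes e_r)$. Define a vector field $J$ by
\[
J_i=-K\cdot\partial_iu+u\cdot\partial_iK+\varpi K_i-2\alpha r^{-2}u_i+(u\cdot K)v_i+(v\cdot K)u_i ,
\]
where the index $i$ denotes Cartesian components. By \eqref{LS},
\[
\nabla\cdot J=2\alpha r^{-2}\{v,u\},\qquad\text{where }\{v,u\}=v\cdot u-3(v\cdot e_r)(u\cdot e_r).
\]
Let $\langle\cdot\rangle$ denote the mean over $\Sp$. Since $J$ is homogeneous of degree $z-2$, we have $\langle\nabla\cdot J\rangle=z\langle J\cdot e_r\rangle$. On $\Sp$, $J\cdot e_r=-(1+3\alpha^2)+O(\epsilon)$, which has mean $-2+O(\epsilon)$. Therefore
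\begin{equation}\label{solv}
z\,(1+O(\epsilon))=-\big\langle\alpha\{v,u\}\big\rangle .
\end{equation}

For any constant vector $\tilde e$, the function $\alpha\{v_1,\tilde e\}$ is odd. So neither the term of order $\epsilon$ nor the undetermined constant in $u_1$ contributes to \eqref{solv}. From \eqref{u1}, $u_1\cdot e_1=\frac32\alpha-\tau\mu+\frac12\alpha\mu^2$ and $u_1\cdot e_r=\frac32\alpha\mu-\frac12\tau$. Thus, on $\Sp$,
\begin{align*}
\{v_1,u_1\}&=2u_1\cdot e_1-10\mu\,u_1\cdot e_r=3\alpha+3\tau\mu-14\alpha\mu^2,\\
\{v_2,e\}&=4\alpha+2\tau\mu-14\alpha\mu^2 .
\end{align*}
We have $\langle\alpha^2\rangle=\frac13$, $\langle\alpha\mu\rangle=\frac\tau3$ and $\langle\alpha^2\mu^2\rangle=\frac{1+2\tau^2}{15}$. Hence \eqref{solv} gives
\[
z=-\Big(\frac73+\frac{5\tau^2}3-\frac{28(1+2\tau^2)}{15}\Big)\epsilon^2+O(\epsilon^3)=\frac{31\tau^2-7}{15}\,\epsilon^2+O(\epsilon^3).
\]
Since $z$ is even in $\epsilon$, the error is $O(\epsilon^4)$. Taking $\tau=1$ and $\tau=0$, we obtain
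\[
z_0=\frac8{5c^2}+O(c^{-4}),\qquad z_1=-\frac7{15c^2}+O(c^{-4}).
\]
The theorem now follows from \eqref{betas} and Theorem \ref{main}$(iii)$. \qed

\end{document}
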